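\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\U}{\mathbb U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Penrose inequality]{A Penrose inequality for manifolds with hyperbolic conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

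\begin{abstract}
We prove the optimal Penrose inequality, with its equality case, for four dimensional asymptotically locally hyperbolic manifolds which retract onto a hyperbolic conformal infinity. The manifold need not be a graph, and the mass may have either sign. In dimensions five to seven we reduce the inequality to Schoen's volume conjecture. The proof rests on a Hawking type mass in higher dimensions, whose monotonicity comes from the Yamabe invariant.
\end{abstract}

\maketitle

\section{Introduction}

The Riemannian Penrose inequality bounds the mass of a time symmetric initial data set from below in terms of the area of its black holes. For an asymptotically flat manifold $(M^n,g)$ with $R_g\ge0$ and outermost minimal boundary it reads
\[
m_{ADM}\ge\frac12\left(\frac{|\p M|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}}.
\]
For $n=3$ it is due to Huisken and Ilmanen \cite{HI} (connected boundary) and Bray \cite{Bray}. Bray and Lee \cite{BL} extended it to $n\le7$, and recently Bi and Zhu \cite{BZ} to all dimensions.

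With a negative cosmological constant the energy condition becomes
\begin{equation}\label{D}
R_g\ge-n(n-1),
\end{equation}
and the cross section at infinity may be any closed space form. When it is a sphere, Neves \cite{Neves} found that the inverse mean curvature flow does not converge well enough to give the inequality. Graphs were treated in \cite{DGS,dLG1} and perturbations of the model in \cite{Amb}, and a proof for $n=3$ has been announced in \cite{OAI}. This paper concerns hyperbolic cross sections, for which black holes can have negative mass.

Throughout we write $d=n-1$. Let $(N^d,\hat g)$ be a closed connected oriented hyperbolic manifold of volume $\vt$, and put
\[
b=\frac{d\rho^2}{V^2}+\rho^2\hat g,\qquad V=\sqrt{\rho^2-1},\qquad N_\rho=\{\rho\}\times N.
\]

\begin{defi}[\cite{CH}]\label{ALH}
Let $(M^n,g)$ be smooth, complete, connected and oriented, with compact boundary. It is asymptotically locally hyperbolic (ALH) with conformal infinity $N$ if the complement of a compact set is identified with $(\rho_0,\infty)\times N$ in such a way that $e=g-b$ satisfies
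\[
|e|_b+|\nabla^be|_b=O(\rho^{-\tau}),\quad\tau>\frac n2,
\]
and $V(R_g+n(n-1))$ is integrable there.
\end{defi}

The ALH mass is
\[
m=\frac1{2d\vt}\lim_{\rho\to\infty}\int_{N_\rho}\U(\nu),\qquad
\U=V(\dv^be-{\rm d}\tr^be)+(\tr^be)\,{\rm d}V-e(\nabla^bV,\cdot).
\]
The model of mass $m$ is the Kottler space
\begin{equation}\label{Kottler}
g_m=\frac{d\rho^2}{V_m^2}+\rho^2\hat g,\qquad V_m^2=\rho^2-1-\frac{2m}{\rho^{n-2}} .
\end{equation}
Its horizon $\{\rho=r\}$ satisfies $2m=r^n-r^{n-2}$. The smallest value of this expression is $2m_c$ and is taken at $r=r_c$, where
\[
r_c=\sqrt{\frac{n-2}n},\qquad m_c=-\frac{r_c^{n-2}}n .
\]
We define the area radius $r$ of the boundary of $M$ by $|\p M|=\vt r^d$. The following problems go back to Chru\'sciel and Simon \cite{CS} for $n=3$. Ge, Wang, Wu and Xia \cite{GWWX} posed them in all dimensions.

\medskip
\noindent{\bf Conjecture 1.} {\it If \eqref{D} holds and $\p M$ is an outermost minimal hypersurface, then
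\begin{equation}\label{PI}
m\ge\frac12\left(r^n-r^{n-2}\right),
\end{equation}
and only the Kottler spaces give equality.}

\medskip
\noindent{\bf Conjecture 2.} {\it If \eqref{D} holds and $\p M=\emptyset$, then $m\ge m_c$.}

\medskip
For $n=3$, Lee and Neves \cite{LN} proved a version of \eqref{PI} with the supremum of the mass aspect in place of $m$. They assume that this supremum is nonpositive and that the horizon has a component of the same genus as $N$. For $n\ge4$ the only cases we know of are graphs with star-shaped mean convex horizon. These are due to de Lima and Gir\~ao \cite{dLG2} for $m\ge0$ and to Ge, Wang, Wu and Xia \cite{GWWX} for $m\ge m_c$. Both proofs use Minkowski type inequalities in the spirit of Brendle, Hung and Wang \cite{BHW}.

As in \cite{LN}, we impose a topological condition. With flat cross sections such a condition is known to be necessary, because of the solitons of Horowitz and Myers \cite{HM}. We say that $M$ \emph{retracts onto its end} if the projection of the end to $N$ extends to a continuous map $\pi:M\to N$. This holds for $[0,\infty)\times N$, and it persists under taking connected sums and removing balls.

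We call $\p M$ \emph{outer-minimizing} if no enclosing hypersurface has less area, and \emph{strictly} so if every other one has more. For $n\le7$ an outermost minimal boundary is strictly outer-minimizing. Our main result is the following.

\begin{theo}\label{thm1}
Let $(M^4,g)$ be an ALH manifold with $R_g\ge-12$ which retracts onto its end. If $\p M$ is minimal and outer-minimizing, possibly disconnected, then
\[
m\ge\frac12\left(\left(\frac{|\p M|}\vt\right)^{\frac43}-\left(\frac{|\p M|}\vt\right)^{\frac23}\right).
\]
If $\p M$ is strictly outer-minimizing, equality holds if and only if $(M,g)$ is isometric to the Kottler space over $N$ of mass $m$.
\end{theo}

The proof uses one fact about $N$.

\medskip
\noindent{\bf (S)} {\it Every closed connected oriented Riemannian $d$-manifold $X$ with scalar curvature at least $-d(d-1)$ and with a map $X\to N$ of nonzero degree has volume at least $\vt$.}

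\medskip
For $d=3$ this follows from the work of Perelman \cite{Per}. Indeed $\vol X\ge v_3\|X\|$ by \cite[Theorem 3.1]{AST}, where $\|\cdot\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron, and $v_3\|X\|\ge v_3\|N\|=\vt$. For $d\ge4$, (S) is Schoen's volume conjecture \cite{Sch} in its form for maps; see \cite{SCV} for its status. Thus Theorem \ref{thm1} is a special case of the next statement.

\begin{theo}\label{thm2}
Let $4\le n\le7$ and let $N$ satisfy {\rm(S)}. Let $(M^n,g)$ be an ALH manifold which satisfies \eqref{D} and retracts onto its end. If $\p M$ is minimal and outer-minimizing, then $r\ge r_c$ and \eqref{PI} holds. If $\p M$ is strictly outer-minimizing, equality holds if and only if $(M,g)$ is isometric to the Kottler space over $N$ of mass $m$.
\end{theo}

We deduce \eqref{PI} from an inequality for boundaries which need not be minimal. Put $\mu_c=-2m_c$. For a closed hypersurface $\Si$ with mean curvature $0\le H\le d$ define
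\begin{equation}\label{Hmass}
\fm(\Si)=\sup_{\mu\ge\mu_c}\left\{\frac1{2\vt}\int_\Si\min_{\la>0}\left[\la\Big(1-\frac{H^2}{d^2}\Big)-\frac1\la+\frac\mu{\la^d}\right]-\frac\mu2\right\}.
\end{equation}
On each slice of the Kottler space $g_m$ this quantity equals $m$.

\begin{theo}\label{thm3}
Let $n$, $N$ and $(M,g)$ be as in the first two sentences of Theorem \ref{thm2}. If $\p M$ is outer-minimizing with mean curvature $H<d$, then $m\ge\fm(\p M)$.
\end{theo}

A covering argument weakens the topological condition. It gives Conjecture 2 for incompressible ends.

\begin{theo}\label{thm4}
Let $4\le n\le7$ and let $N$ satisfy {\rm(S)}. Let $(M^n,g)$ be an ALH manifold which satisfies \eqref{D}, and suppose that $\pi_1(N)\to\pi_1(M)$ is injective. If $\p M$ is empty, or minimal and outer-minimizing, then
\[
m\ge\frac12\left(\bar r^n-\bar r^{n-2}\right)\ge m_c,\qquad \bar r=\max\{r,r_c\}.
\]
\end{theo}

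\begin{rema}
For $n=4$ all four theorems are unconditional. For $5\le n\le7$ they depend on {\rm(S)}, which we do not prove. The cases $n=3$ and $n\ge8$ are not treated.
\end{rema}

The Geroch monotonicity of the Hawking mass \cite{Ger,HI} depends on the Gauss-Bonnet theorem. Cai and Galloway \cite{CG} replaced that theorem by the Yamabe invariant in the study of a single stable horizon. This does not work along the inverse mean curvature flow, because the Yamabe invariant supplies its own test function, while the flow prescribes one. A higher dimensional Geroch argument under an additional hypothesis is discussed in \cite{MOS}.

The mass \eqref{Hmass} is built so that its first variation has a sign when the speed is the first eigenfunction of a Schr\"odinger operator, whatever that eigenfunction is. It is related in spirit to the outer entropy of \cite{BNR}. We do not construct a flow with this speed. We maximize the mass over a compact class of regions and show that a maximizer could be improved. The use of a variational problem in place of a flow goes back to Bray \cite{BrayT}. We also use the minimizing hulls of \cite{HI} and Gromov's $\mu$-bubbles \cite{Gro}.

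\section{Kottler-Schwarzschild space and a Hawking type mass}

From here until the proof of Theorem \ref{thm4} we assume that $4\le n\le7$, that $N$ satisfies (S), that $(M,g)$ satisfies \eqref{D} and retracts onto its end, and that $H<d$ on $\p M$. Normals $\nu$ point towards infinity and $H=\dv\nu$. The Jacobi operator is $L=-\Delta-|A|^2-\Ric(\nu,\nu)$.

The slice $N_\rho$ of the Kottler space \eqref{Kottler} has mean curvature $H=dV_m/\rho$, so that
\[
2m=\rho^n\Big(1-\frac{H^2}{d^2}\Big)-\rho^{n-2}.
\]
In \eqref{Hmass} the radius $\rho$ is replaced by a function $\la$ on $\Si$, and $\mu$ is a Lagrange multiplier for the constraint $\int_\Si\la^{-d}=\vt$. For $\mu>0$ and $H\in[0,d]$ set
\[
\Phi_\mu(H)=\min_{\la>0}\left[\la\Big(1-\frac{H^2}{d^2}\Big)-\frac1\la+\frac\mu{\la^d}\right],\qquad
\fm_\mu(\Si)=\frac1{2\vt}\int_\Si\Phi_\mu(H)-\frac\mu2 .
\]
The minimum is attained at the unique positive root $\la=\la_\mu(H)$ of
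\[
\la^n\Big(1-\frac{H^2}{d^2}\Big)+\la^{n-2}=d\mu .
\]
This root is smooth in $(\mu,H)$ and strictly increasing in each variable. Put
\[
Q_\mu(H)=\frac d2\left(n\Big(1-\frac{H^2}{d^2}\Big)-\frac{d-1}{\la_\mu(H)^2}\right).
\]
One checks directly

\begin{lemm}\label{lemPhi}
With a prime denoting the derivative in $H$,
\begin{equation}\label{Phi}
\Phi_\mu=\frac{2\la_\mu Q_\mu}{d^2},\qquad\Phi_\mu'=-\frac{2\la_\mu H}{d^2},\qquad\p_\mu\Phi_\mu=\la_\mu^{-d},\qquad\Phi_\mu'Q_\mu+\Phi_\mu H=0 .
\end{equation}
Thus $\Phi_\mu$ is decreasing and $\Phi_\mu''<0$. Moreover $Q_\mu(d)<0$, and $Q_\mu(0)$ and $\Phi_\mu(0)$ have the sign of $\mu-\mu_c$. If $\Si$ has constant mean curvature $h$ and area $\vt r_\Si^d$, then for the $\mu$ with $\la_\mu(h)=r_\Si$,
\begin{equation}\label{cmc}
\fm_\mu(\Si)=\frac12\left(r_\Si^n\Big(1-\frac{h^2}{d^2}\Big)-r_\Si^{n-2}\right).
\end{equation}
\end{lemm}

By \eqref{Phi}, the first variation of $2\vt\fm_\mu$ at a smooth hypersurface with normal speed $\varphi$ is $\int\Phi_\mu'(H)(L-Q_\mu(H))\varphi$. Since $\Phi_\mu'\le0$, we want the first eigenvalue of $L-Q_\mu(H)$ to be nonpositive. For a bounded function $Q$ on $\Si$ write
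\[
I_Q(\varphi)=\int_\Si|\nabla\varphi|^2-\left(|A|^2+\Ric(\nu,\nu)+Q\right)\varphi^2 .
\]

\begin{lemm}\label{lemY}
Let $\Si\subset M$ be a closed hypersurface of class $W^{2,p}$, $p>d$, with bounded mean curvature and homologous to the slices $N_\rho$. Let $q>0$ be a bounded function with $\int_\Si q^{d/2}\le\vt$, and put
\[
Q=\frac d2\left(n\Big(1-\frac{H^2}{d^2}\Big)-(d-1)q\right).
\]
Then $I_Q(\psi)\le0$ for some $\psi\ne0$ in $H^1(\Si)$. If $I_Q\ge0$ on $H^1(\Si)$, then $\Si$ is connected and umbilic, $q$ is constant, $\int_\Si q^{d/2}=\vt$, and
\[
L=-\Delta+Q,\qquad R_\Si=-d(d-1)q .
\]
\end{lemm}

\begin{proof}
Define $R_\Si\in L^{p/2}$ by the Gauss equation. Then
\begin{equation}\label{Gauss}
2I_Q(\varphi)=\int_\Si2|\nabla\varphi|^2+\left(R_\Si+d(d-1)q-(R_g+nd)-|\mathring A|^2\right)\varphi^2 .
\end{equation}
The map $\pi|_\Si$ has degree one, so some component $X$ of $\Si$ has nonzero degree. Approximate $X$ in $W^{2,p}$ by smooth hypersurfaces $X_j$, in a smooth extension of $M$ if necessary. By (S) and the solution of the Yamabe problem, the Yamabe constant of $X_j$ is at most $-d(d-1)\vt^{2/d}$.

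Let $\psi_j$ be the minimizers, with unit norm in $L^{2d/(d-2)}$. The metrics converge uniformly and the scalar curvatures converge in $L^{p/2}$ with $p>d$. Hence a subsequence converges weakly in $H^1$ to a function $\psi$ with
\[
\int_Xa_d|\nabla\psi|^2+R_\Si\psi^2\le-d(d-1)\vt^{2/d},\qquad\|\psi\|_{2d/(d-2)}\le1,
\]
where $a_d=4(d-1)/(d-2)>2$. In particular $\psi\ne0$. Extend $\psi$ by zero. By H\"older's inequality $\int q\psi^2\le\vt^{2/d}$, and \eqref{Gauss} gives
\[
2I_Q(\psi)\le-\int_X(a_d-2)|\nabla\psi|^2+\left(R_g+nd+|\mathring A|^2\right)\psi^2\le0 .
\]
If $I_Q\ge0$, equality holds at each step. Then $\psi$ and $q$ are constant on $X$, and $\int_Xq^{d/2}=\vt$, which forces $X=\Si$. Also $\mathring A=0$ and $R_g=-nd$ along $\Si$. Finally the constant $\psi$ minimizes $I_Q$, so the potential of $I_Q$ vanishes.
\end{proof}

Taking $q=r_\Si^{-2}$, we see that the first eigenvalue of $L$ on such a hypersurface of constant mean curvature $h$ and area $\vt r_\Si^d$ satisfies
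\begin{equation}\label{eig}
\Lambda_1(\Si)\le\frac{nd}2\left(1-\frac{h^2}{d^2}-\frac{r_c^2}{r_\Si^2}\right).
\end{equation}
The following consequence is essentially contained in \cite{CG,Gal,Mor}.

\begin{lemm}\label{lemrc}
If $\p M$ is minimal and outer-minimizing, then $r\ge r_c$. If it is strictly outer-minimizing, then $r>r_c$.
\end{lemm}

\begin{proof}
The boundary is stable, so $r\ge r_c$ by \eqref{eig}. If $r=r_c$, Lemma \ref{lemY} shows that $\p M$ is connected and $L=-\Delta$. The implicit function theorem gives a foliation $\Si_t$ near $\Si_0=\p M$ with constant mean curvatures $h(t)$ and speeds $\varphi_t>0$. We have $L\varphi_t=h'(t)$. Pairing with the first eigenfunction gives $h'(t)\le\Lambda_1(\Si_t)\max\varphi_t$ whenever $h'(t)>0$. Since $|\Si_t|\ge|\Si_0|$, we obtain from \eqref{eig}
\[
h'(t)\le C\left(|\Si_t|-|\Si_0|\right)\le C\int_0^th^+ .
\]
Hence $h\le0$ and $|\Si_t|\le|\Si_0|$, so $\p M$ is not strictly outer-minimizing.
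\end{proof}

\section{The ALH mass and mean convex regions}

Extend $(M,g)$ smoothly across $\p M$ by a thin collar $\Om_0$, foliated by parallel hypersurfaces with $H<d$, and call the result $M'$. A \emph{region} is a bounded set $\Om\supset\Om_0$ of finite perimeter. We write $\Si=\p\Om$ for its boundary in the interior of $M'$ and $|\p\Om|$ for its perimeter there. Note that $\Si\subset M$ is homologous to the slices.

For $\ve\in[0,1]$ let $\cK_\ve$ be the class of regions $\Om$ such that
\begin{align}
|\p\Om|&\le|\p F|-\ve\vol(F\setminus\Om)&&\text{for all regions }F\supset\Om,\label{out}\\
|\p\Om|&\le|\p F|+d\,\vol(\Om\setminus F)&&\text{for all }F\subset\Om\text{ with }\Om\setminus F\Subset{\rm int}\,M'.\label{in}
\end{align}
Clearly $\cK_\ve\subset\cK_0$. The case $\ve>0$ is needed only for rigidity. The collar satisfies \eqref{in} by the divergence theorem, so $\Om_0\in\cK_0$ if $\p M$ is outer-minimizing.

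\begin{lemm}\label{lemreg}
\begin{enumerate}[(1)]
\item If $\Om\in\cK_\ve$, then $\Si$ is a closed embedded hypersurface of class $W^{2,p}$ for all $p<\infty$, and $\ve\le H\le d$. Each unit ball centered on $\Si$ contains area at least $c_0>0$ of $\Si$, with $c_0$ independent of $\Om$.
\item A sequence $\Om_j\in\cK_\ve$ in a fixed compact set has a subsequence converging to some $\Om\in\cK_\ve$, with $\Si_j\to\Si$ in $C^1$ and weakly in $W^{2,p}$. If $\mu_j\to\mu$, then $\limsup\fm_{\mu_j}(\Si_j)\le\fm_\mu(\Si)$. If $\fm_{\mu_j}(\Si_j)\to\fm_\mu(\Si)$, then $H_j\to H$ in $L^2$.
\end{enumerate}
\end{lemm}

\begin{proof}
Perimeter is submodular:
\[
|\p(E\cup F)|+|\p(E\cap F)|\le|\p E|+|\p F| .
\]
So \eqref{out} and \eqref{in} give $|\p\Om|\le|\p F|+d\vol(\Om\triangle F)$ for all compactly supported variations $F$. For such almost minimizers and $n\le7$, the boundary is $C^{1,\alpha}$, density estimates hold, and $L^1$ convergence improves to $C^1$ convergence \cite{Tam,Mag}. The density estimates are uniform because unit balls in the end are uniformly bi-Lipschitz to Euclidean ones. One-sided variations give $\ve\le H\le d$, and elliptic theory gives the $W^{2,p}$ bounds.

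Conditions \eqref{out} and \eqref{in} pass to limits. Writing $\Si_j$ as graphs, the area elements converge uniformly and $H_j\rightharpoonup H$. The last two claims follow from $\Phi_\mu''<0$.
\end{proof}

\begin{lemm}\label{lemhull}
Let $\Om\in\cK_0$. Let $h$ be a measurable function with $\ve\le h\le d$, equal to $\ve$ outside a compact set $K\supset\Om$. Then
\begin{equation}\label{bubble}
F\longmapsto|\p F|-\int_{F\setminus\Om}h
\end{equation}
has a minimizer among regions $F\supset\Om$. All minimizers belong to $\cK_\ve$ and lie in a compact set depending only on $K$.

For $h\equiv\ve$ there is a largest minimizer $\Om^\ve$, the $\ve$-hull of $\Om$. Its boundary satisfies $|\Si^\ve|\ge|\Si|$ and
\begin{equation}\label{hull}
\int_{\Si^\ve}\Phi_\mu(H)\ge\int_\Si\Phi_\mu(\max\{H,\ve\})+\Phi_\mu(\ve)\left(|\Si^\ve|-|\Si|\right).
\end{equation}
If $\Om\in\cK_\ve$, then $|\Si^\ve|-|\Si|=\ve\vol(\Om^\ve\setminus\Om)$.
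\end{lemm}

\begin{proof}
The far slices have mean curvature greater than $\ve$. Hence cutting off the part of $F$ beyond one of them decreases \eqref{bubble}, and a minimizer $E$ exists. It satisfies \eqref{out} because $h\ge\ve$. For $F\subset E$ we have
\[
|\p E|\le|\p(F\cup\Om)|+d\vol(E\setminus(F\cup\Om)),\qquad|\p\Om|\le|\p(F\cap\Om)|+d\vol(\Om\setminus F).
\]
Adding these and using submodularity gives \eqref{in}.

By submodularity a union of minimizers is a minimizer, so $\Om^\ve$ exists. On $\Si^\ve\setminus\Si$ we have $H=\ve$. On $\Si^\ve\cap\Si$ the two mean curvatures agree almost everywhere, since both hypersurfaces are $W^{2,p}$. Therefore
\[
\int_{\Si^\ve}\left(\Phi_\mu(\ve)-\Phi_\mu(H)\right)\le\int_\Si\left(\Phi_\mu(\ve)-\Phi_\mu(\max\{H,\ve\})\right),
\]
which is \eqref{hull}. The inequality $|\Si^\ve|\ge|\Si|$ is \eqref{out} for $\Om$. If $\Om\in\cK_\ve$, then $\Om$ is itself a minimizer, which gives the last claim.
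\end{proof}

Note that $(\Om^\ve)^\ve=\Om^\ve$. Also, for $\Om\in\cK_0$ and $\mu\ge\mu_c$,
\begin{equation}\label{hull0}
\fm_\mu(\Si^0)\ge\fm_\mu(\Si),\qquad|\Si^0|=|\Si| .
\end{equation}

We now compare $\fm_\mu$ with the ALH mass. On the end write $\rho=\cosh s$ and $a=\tanh s$, so that $b=ds^2+\rho^2\hat g$ and $V=a\rho$. We take $\rho_0$ large, put $\rho_1=2\rho_0$, and set $\rho=\rho_0$ on the rest of $M'$. Since $n\ge4$, we have $\tau>2$.

Let $\xi$ be the unit normal of the slices for $g$, let $\bar H=\dv\xi$, and let $\hat\rho^{\,d}$ be their area element relative to $\hat g$. Then
\[
\nabla\xi=a({\rm Id}-\xi\otimes\xi)+O(\rho^{-\tau}),\qquad\bar H=da+O(\rho^{-\tau}),\qquad\hat\rho=\rho\,(1+O(\rho^{-\tau})).
\]
Here and below $da$ is the product of $d$ and $a$.

\begin{lemm}\label{lemW}
On the end there is a vector field $W=O(\rho^{1-\tau})$ with integrable divergence, whose flux through $N_\rho$ tends to $2\vt m$, such that
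\[
\ip W\xi=\hat\rho\Big(1-\frac{\bar H^2}{d^2}\Big)-\frac1{\hat\rho}+O(\rho^{1-2\tau}).
\]
\end{lemm}

\begin{proof}
Let $e_0=e(\p_s,\p_s)$, let $X$ be the tangential part of $e(\p_s,\cdot)$, and let $k$ be the restriction of $e$ to the slices. With $\dv$ and $\tr$ taken on the slices of $b$,
\begin{align*}
\U(\p_s)&=V\left(\dv X+da\,e_0-\p_s\tr k\right)+\rho^{-1}\tr k,\\
\bar H-da&=\tfrac12\p_s\tr k-\dv X-\tfrac12da\,e_0+O(\rho^{-2\tau}),\\
\hat\rho&=\rho\left(1+\tfrac1{2d}\tr k+O(\rho^{-2\tau})\right).
\end{align*}
Hence
\[
\hat\rho\Big(1-\frac{\bar H^2}{d^2}\Big)-\frac1{\hat\rho}=\frac1d\left(\U(\p_s)+V\dv X\right)+O(\rho^{1-2\tau}).
\]
By \cite[Section 2]{CH} there is a field $\tilde\U=\U+O(\rho^{1-2\tau})$ with integrable $b$-divergence. The field
\[
W'=V(\dv X)\,\p_s-\rho^{-d}\mathcal L_{\p_s}(\rho^dVX)
\]
is $O(\rho^{1-\tau})$, is divergence free for $b$, and has no flux through the slices. Take $W=\frac1d(\tilde\U+W')$, multiplied by the ratio of the volume elements of $b$ and $g$.
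\end{proof}

For $\Om\in\cK_0$ put $c=\ip\nu\xi$ on the part of $\Si$ in the end. For a Lipschitz function $y(s)$ we have, almost everywhere,
\begin{equation}\label{divY}
\dv_\Si(y\xi)=y\bar H+(y'-ay)(1-c^2)+O\big((|y|+|y'|)\rho^{-\tau}\big)\sqrt{1-c^2}.
\end{equation}
The square root appears because $\ip{\nabla_\nu\xi}\nu=\ip{\nabla_\nu\xi}{\nu-c\xi}$. For every Lipschitz field $Y$,
\begin{equation}\label{first}
\int_\Si\dv_\Si Y-H\ip Y\nu=0 .
\end{equation}
Let $\sigma(\varrho)$ be the $\hat g$-volume of $N_\varrho\setminus\Om$. Comparing $\Om$ with $\Om\cup\{\rho<\varrho\}$ in \eqref{out} gives
\begin{equation}\label{growth}
|\Si\cap\{\rho<\varrho\}|\le2\varrho^d\sigma(\varrho)\le2\vt\varrho^d\qquad\text{for almost all }\varrho>\rho_0 .
\end{equation}
Fix a smooth nondecreasing cutoff $\zeta(\rho)$ which vanishes near $\rho_0$ and equals $1$ for $\rho\ge\rho_1$.

\begin{prop}\label{proplim}
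We have $\displaystyle\limsup_{\mu\to\infty}\ \sup_{\Om\in\cK_0}\fm_\mu(\Si)\le m$.
\end{prop}

\begin{proof}
Constants are independent of $\Om$ and $\mu$. Define $t$ by $\mu=t^n/100$, and put
\[
\ell=\max\{\rho,t\},\qquad\la=\ell\hat\rho/\rho,\qquad y=a\ell,\qquad Y=\zeta y\xi,\qquad w=\zeta(\rho/\ell)^d .
\]
Let $\chi(\rho)$ be a cutoff with bounded gradient which vanishes for $\rho\le t/4$ and equals $1$ for $\rho\ge t/2$. Let $Z=\hat\rho^{-d}\p_s/\ip{\p_s}\xi$. This field is dual to the pull-back of the volume form of $\hat g$, so it is divergence free with flux $\vt$. It satisfies
\[
\ip Z\nu=\hat\rho^{-d}\left(c+O(\rho^{-\tau})\sqrt{1-c^2}\right).
\]
We claim that almost everywhere on $\Si$
\begin{multline}\label{point}
\Phi_\mu(H)-\frac2d\left(\dv_\Si Y-H\ip Y\nu\right)\\
\le\ip{\chi W+\mu wZ}\nu+C\frac{(t-\rho)^+}{\rho^2}+C\rho^{1-2\tau}\mathbf 1_{\{\rho\ge t/2\}} .
\end{multline}
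Where $\rho\le\rho_1$ this is clear, since $\Phi_\mu\le2t$ and the other terms are $O(t)$.

Let $\rho>\rho_1$, and use $\la$ as a competitor in the definition of $\Phi_\mu$. Since $H\ge0$,
\[
-\la\frac{H^2}{d^2}+\frac2dHyc\le\frac{y^2}\la(c^+)^2 .
\]
We have $y'-ay\ge-\ell a^2$ and $2/d\le2/3$. Also $1-(c^+)^2$ is at least $1-c^2$ and at least $(1-c)/2$. Thus for $\rho_0$ large
\[
-\frac{y^2}\la\left(1-(c^+)^2\right)-\frac2d(y'-ay)(1-c^2)\le-\frac\ell8(1-c).
\]
By \eqref{divY}, the left side of \eqref{point} is therefore at most
\[
B+\mu\la^{-d}-\frac\ell8(1-c)+C\ell\rho^{-\tau}\sqrt{1-c},
\]
where
\[
B=\la-\frac1\la+\frac{y^2}\la-\frac2dy\bar H=\la\Big(1-\frac{\bar H^2}{d^2}\Big)-\frac1\la+O(\ell\rho^{-2\tau}).
\]
Because $\mu\la^{-d}\le\ell/50$,
\[
\mu\la^{-d}\le\mu w\ip Z\nu+\frac\ell{50}(1-c)+C\ell\rho^{-\tau}\sqrt{1-c}.
\]
Next, $1-\bar H^2/d^2=O(\rho^{-2})$ and $\la-\hat\rho=O((t-\rho)^+)$. With Lemma \ref{lemW} and $|\nu-\xi|^2=2(1-c)$ this gives
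\[
B\le\ip{\chi W}\nu+C\frac{(t-\rho)^+}{\rho^2}+C\ell\rho^{-\tau}\sqrt{1-c}+C\ell\rho^{-2\tau}.
\]
(For $\rho<t/2$ both $B$ and $W$ are $O(t\rho^{-2})$.) Young's inequality absorbs the square roots at the cost of $C\ell\rho^{-2\tau}$, and \eqref{point} follows.

We integrate \eqref{point}. Put
\[
D=\int_{\rho_1}^t\sigma(\varrho)\varrho^{d-1}\,{\rm d}\varrho\ge0 .
\]
The divergence theorem on $M'\setminus\Om$ gives
\[
\int_\Si\ip{\chi W}\nu\le2\vt m+o(1)+Ct^{1-\tau}D,\qquad
\mu\int_\Si w\ip Z\nu\le\mu\vt-\frac d{100}\,tD,
\]
where $o(1)\to0$ as $t\to\infty$, uniformly in $\Om$. By \eqref{growth} the last term of \eqref{point} contributes $O(t^{n-2\tau})=o(1)$. Considering $\rho\le\sqrt t$ and $\rho\ge\sqrt t$ separately, we see that
\[
\frac{(t-\rho)^+}{\rho^2}\le\frac{Ct}{\log t}\log^+\frac t{\max\{\rho,\rho_1\}} .
\]
By \eqref{growth} again,
\[
\int_\Si\log^+\frac t{\max\{\rho,\rho_1\}}=\int_{\rho_1}^t|\Si\cap\{\rho<\varrho\}|\frac{{\rm d}\varrho}\varrho\le2D .
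\]
Together with \eqref{first} we obtain
\[
2\vt\,\fm_\mu(\Si)\le2\vt m+o(1)+\left(Ct^{-\tau}+\frac C{\log t}-\frac d{100}\right)tD .
\]
The last term is nonpositive for large $t$.
\end{proof}

\begin{lemm}\label{lembound}
\begin{enumerate}[(1)]
\item Regions in $\cK_0$ of bounded perimeter, or of bounded volume, lie in a fixed compact set.
\item For $\mu$ in a compact subset of $(0,\infty)$ and $\Om\in\cK_0$, we have $\fm_\mu(\Si)\to-\infty$ uniformly as $|\Si|\to\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By \eqref{in} with $F=\Om_0$, bounded volume implies bounded perimeter. By the density estimate the components of $\Si$ then have bounded diameter. Suppose one of them is far out in the end. It lies in a ball of bounded radius which, for $b$, is isometric to a ball in hyperbolic space. Let $u$ be the $b$-distance from the center and take $Y=\nabla^b\cosh u$. Then
\[
\dv_\Si Y-H\ip Y\nu\ge d(\cosh u-\sinh u)-o(1)>0 .
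\]
This contradicts \eqref{first} on that component.

(2) Since $d\ge3$ and $0\le H\le d$, for all $c\in[-1,1]$
\[
1-\frac{Hc}d-\frac{1-c^2}d\ge\frac13\Big(1-\frac Hd\Big).
\]
So \eqref{divY}, \eqref{first} with $Y=\zeta\xi$, and \eqref{growth} give, for each $\varrho>\rho_1$,
\[
\int_\Si\Big(1-\frac Hd\Big)\le C\int_\Si\rho^{-2}\le C\left(\varrho^d+\varrho^{-2}|\Si|\right).
\]
Thus the left side is $o(|\Si|)$. Fix a constant $\la$ with $\mu\la^{-d}\le1/(2\la)$. Then $\Phi_\mu(H)\le2\la(1-H/d)-1/(2\la)$, and the claim follows.
\end{proof}

\section{An outward deformation}

The next proposition takes the place of the Geroch monotonicity formula. We cannot simply move $\Si$ with the speed of an eigenfunction, because $H$ is only a bounded function and the deformed region must stay in $\cK_\ve$. We obtain the deformation from Lemma \ref{lemhull}.

\begin{prop}\label{propdef}
Let $\Om\in\cK_\ve$ with $\Om^\ve=\Om$. Let $\mu>0$ and $\eta\in\mathbb R$ satisfy
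\[
Q_\mu(d)+\eta\le0\le Q_\mu(\ve)+\eta ,
\]
and suppose that $I_Q$ takes a negative value for $Q=Q_\mu(H)+\eta$. Then for each $\beta>0$ there is $\Om'\in\cK_\ve$ containing $\Om$, with $0<\vol(\Om'\setminus\Om)<\beta$ and
\[
2\vt\left(\fm_\mu(\Si')-\fm_\mu(\Si)\right)\ge\Big(\min_{[\ve,d]}\,(\eta\Phi_\mu')-\beta\Big)\vol(\Om'\setminus\Om).
\]
\end{prop}

\begin{proof}
Fix $p>d$ and a small $\gamma>0$. Choose a smooth vector field $T$ on $M'$ with $\|T-\nu\|_{W^{1,p}(\Si)}\le\gamma$. The tangential part $T^\top$ and the function $\ip T\nu-1$ are then $O(\gamma)$ in $W^{1,p}$, and hence in $C^0$. Below, constants $C$ depend on $\Si$, $\mu$ and $\eta$, but not on $\gamma$.

Let $(x,z)$ denote the point reached from $x\in\Si$ at time $z$ by the flow of $T$. For $v\ge0$ small in $C^1(\Si)$ let $\Om_v=\Om\cup\{(x,z):0\le z<v(x)\}$. Computations may be done in the smooth flow coordinates over a nearby smooth hypersurface, in which $\Si$ is a $W^{2,p}$ graph. Put
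\[
h(x,z)=H(x)+Q(x)z .
\]
For small $z\ge0$ the map $H\mapsto H+(Q_\mu(H)+\eta)z$ is increasing. By the assumption on $\eta$ it sends $[\ve,d]$ into itself. Thus $\ve\le h\le d$ for small $z\ge0$.

\medskip\noindent{\bf Step 1: the second variation.}
Let
\[
J(v)=|\p\Om_v|-|\p\Om|-\int_{\Om_v\setminus\Om}h .
\]
The first variation of $J$ vanishes. So for fixed $T$, as $\|v\|_{C^1}\to0$,
\[
J(v)=\tfrac12I^T(v)+o(\|v\|_{H^1}^2)
\]
with a quadratic form $I^T$. If $\Si$ and $Q$ are smooth, the second variation formula gives $I^T(v)=I_{\p_\nu h}(\varphi)$, where
\[
\varphi=\ip T\nu v,\qquad\p_\nu h=\frac{Q-\ip{T^\top}{\nabla H}}{\ip T\nu}.
\]
After an integration by parts this becomes
\[
I^T(v)=I_{Q/\ip T\nu}(\varphi)-\int_\Si H\dv_\Si\left(\frac{\varphi^2T^\top}{\ip T\nu}\right).
\]
Both sides are continuous under $W^{2,p}$ convergence of $\Si$ and $L^p$ convergence of $Q$, so the identity holds in our setting. Multiplication by $W^{1,p}$ functions is bounded on $H^1$, and hence
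\begin{equation}\label{second}
|I^T(v)-I_Q(v)|\le C\gamma\|v\|_{H^1}^2 .
\end{equation}

\medskip\noindent{\bf Step 2: the new region.}
For small $\delta>0$ let $h_\delta=h$ on $\{0<z<\delta\}$ and $h_\delta=\ve$ elsewhere. Let $\Om'\in\cK_\ve$ minimize \eqref{bubble} for $h_\delta$. As $\delta\to0$, any limit of these regions minimizes \eqref{bubble} for $h\equiv\ve$, and so equals $\Om$ because $\Om^\ve=\Om$. By Lemma \ref{lemreg}, $\Om'=\Om_v$ with $v\ge0$ and $v\to0$ in $C^1$.

There is a $C^1$ function $v_0\ge0$ with $I_Q(v_0)<0$. For $\gamma$ small, \eqref{second} gives $J(sv_0)<0$ for all small $s>0$. Thus $\Om$ is not a minimizer, and $v\not\equiv0$.

We have $h_\delta\le h$ on $\Om_v\setminus\Om$. On $\{v>0\}$, inward variations therefore show that the mean curvature $H'$ of $\Si'$ satisfies
\begin{equation}\label{Hprime}
H'(x,v(x))\le H(x)+Q(x)v(x)\quad\text{almost everywhere.}
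\end{equation}
On $\{v=0\}$ we have $H'=H$ almost everywhere, so \eqref{Hprime} holds there too.

Comparing $\Om'$ with $\Om$ and using $h_\delta\le h$ again gives $J(v)\le0$. By Step 1, $I_Q(v)\le C\gamma\|v\|_{H^1}^2$ for $\delta$ small. On the other hand $|A|^2\in L^{p/2}$ with $p>d$, so interpolation gives
\[
I_Q(v)\ge\tfrac12\|v\|_{H^1}^2-C\|v\|_{L^1}^2 .
\]
Hence, for $\gamma$ small and then $\delta$ small,
\begin{equation}\label{H1}
\|v\|_{H^1}\le C\int_\Si v .
\end{equation}

\medskip\noindent{\bf Step 3: the change of mass.}
The area element of $\Si'$ relative to that of $\Si$ is
\[
1+\ip T\nu Hv+v\dv_\Si T^\top+\ip{T^\top}{\nabla v}+O(v^2+|\nabla v|^2),
\]
where the last constant depends on $T$. Since $\Phi_\mu$ is decreasing, \eqref{Hprime} gives $\Phi_\mu(H')\ge\Phi_\mu(H+Qv)$. Expanding, we find for $\delta$ small
\[
\int_{\Si'}\Phi_\mu(H')-\int_\Si\Phi_\mu(H)\ge\int_\Si\left(\Phi_\mu'(H)Q+\Phi_\mu(H)H\right)v-C\gamma\|v\|_{H^1}.
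\]
By \eqref{Phi} the integrand on the right is $\eta\Phi_\mu'(H)v$. Finally $\vol(\Om'\setminus\Om)=(1+O(\gamma))\int_\Si v$. The proposition follows from \eqref{H1} on choosing first $\gamma$ and then $\delta$ small.
\end{proof}

\begin{lemm}\label{lemmax}
Let $\Om\in\cK_0$ with $\Om^0=\Om$, and let $\mu$ be a local maximum point of $\fm_\mu(\Si)$ on $[\mu_c,\infty)$. For each $\alpha>0$ there are regions $\Om'\in\cK_0$ containing $\Om$, with $\vol(\Om'\setminus\Om)$ arbitrarily small, such that
\[
\fm_\mu(\Si')+\alpha\vol(\Om'\setminus\Om)>\fm_\mu(\Si).
\]
\end{lemm}

\begin{proof}
The derivative of $\fm_\mu(\Si)$ in $\mu$ is nonpositive. By \eqref{Phi} this says $\int_\Si\la_\mu(H)^{-d}\le\vt$. Apply Lemma \ref{lemY} with $q=\la_\mu(H)^{-2}$. It shows that $I_{Q_\mu(H)+\eta}$ takes a negative value for every $\eta>0$. Since $Q_\mu(d)<0\le Q_\mu(0)$, Proposition \ref{propdef} applies for small $\eta$. Choose $\eta$ and $\beta$ with $\eta|\Phi_\mu'(d)|+\beta<2\vt\alpha$.
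\end{proof}

\section{Penrose type inequalities}

We begin with the inequality from which the others follow.

\begin{theo}\label{thmK}
For all $\Om\in\cK_0$ and $\mu\ge\mu_c$ we have $\fm_\mu(\Si)\le m$.
\end{theo}

\begin{proof}
Suppose that some pair $(\Om,\mu)$ has $\fm_\mu(\Si)>m+2\delta$ with $\delta>0$. Consider
\[
\cS=\{(\Om,\mu)\in\cK_0\times[\mu_c,\infty):\fm_\mu(\Si)\ge m+\delta\}.
\]
By Proposition \ref{proplim}, $\mu$ is bounded on $\cS$. By Lemma \ref{lembound} the regions then lie in a fixed compact set, so $\cS$ is compact by Lemma \ref{lemreg}.

Choose $\alpha>0$ with $\alpha\vol(\Om)<\delta$ on $\cS$. The upper semicontinuous function $\fm_\mu(\Si)+\alpha\vol(\Om)$ attains its maximum on $\cS$. At a maximum point $\fm_\mu(\Si)>m+\delta$, and $\Om^0=\Om$ by \eqref{hull0}. Lemma \ref{lemmax} now gives a better pair in $\cS$, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm3}.} Apply Theorem \ref{thmK} to $\Om_0\in\cK_0$. \qed

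\medskip
\noindent{\it Proof of Theorems \ref{thm1} and \ref{thm2}.}
By Lemma \ref{lemrc}, $r\ge r_c$. So the value of $\mu$ with $\la_\mu(0)=r$ is at least $\mu_c$, and \eqref{PI} follows from Theorem \ref{thmK} and \eqref{cmc}. The Kottler spaces give equality.

Now assume that equality holds and that $\p M$ is strictly outer-minimizing. Then $r>r_c$ and $m>m_c$. Let
\[
\cE=\{(\Om,\mu)\in\cK_0\times[\mu_c,\infty):\fm_\mu(\Si)=m\}.
\]
The collar $\Om_0$ occurs in $\cE$. Since $\Phi_{\mu_c}\le0$, we have $\fm_{\mu_c}\le m_c$, so $\mu>\mu_c$ on $\cE$. Thus $Q_\mu(0)$ and $\Phi_\mu(0)$ are positive on $\cE$. By Theorem \ref{thmK} the $\mu$-derivative of $\fm_\mu$ vanishes there, that is, $\int_\Si\la_\mu(H)^{-d}=\vt$.

\medskip\noindent{\bf Step 1:} {\it if $(\Om,\mu)\in\cE$ and $\Om^0=\Om$, then $I_{Q_\mu(H)}\ge0$.}

Suppose not. Choose $\eta\in(0,Q_\mu(0))$ such that $I_{Q_\mu(H)-\eta}$ takes a negative value. There is $\delta>0$ such that the same is true on $\Si'$ whenever
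\[
\Om\subset\Om'\in\cK_0,\qquad\vol(\Om'\setminus\Om)\le\delta,\qquad\fm_\mu(\Si')\ge m-\delta .
\]
Indeed, as $\delta\to0$ such regions converge to $\Om$, their mean curvatures converge in $L^2$ by Lemma \ref{lemreg}, and $\int|A|^2\varphi^2$ is lower semicontinuous.

Let $\ve>0$ be small. Since $\Om^0=\Om$, we have $\vol(\Om^\ve\setminus\Om)\to0$ as $\ve\to0$. By \eqref{hull} and $\Phi_\mu'(0)=0$, we have $\fm_\mu(\Si^\ve)\ge m-C\ve^2$. Fix $c_1>0$, independent of $\ve$, such that $\alpha=c_1\ve$ satisfies
\[
2\vt\alpha<\min\{\ve\Phi_\mu(\ve),\ \eta|\Phi_\mu'(\ve)|\}.
\]
Maximize
\[
G(\Om')=\fm_\mu(\Si')-\alpha\vol(\Om'\setminus\Om)
\]
over $\Om'\in\cK_\ve$ with $\Om'\supset\Om$ and $\vol(\Om'\setminus\Om)\le\delta$. The maximum is at least $G(\Om^\ve)\ge m-o(\ve)$. Let $\Om''$ be the $\ve$-hull of a maximizer. By Lemma \ref{lemhull} and the choice of $\alpha$, passing to this hull does not decrease $G$.

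If $\vol(\Om''\setminus\Om)<\delta$, then $\Om''$ is a maximizer. But Proposition \ref{propdef}, with $-\eta$ in place of $\eta$, increases $G$. Hence $\vol(\Om''\setminus\Om)\ge\delta$, and
\[
\fm_\mu(\Si'')\ge m-o(\ve)+c_1\delta\ve>m
\]
for small $\ve$. This contradicts Theorem \ref{thmK}.

\medskip\noindent{\bf Step 2:} {\it for every $(\Om,\mu)\in\cE$ we have $\Om^0=\Om$. The hypersurface $\Si$ is smooth, connected and umbilic. If $|\Si|=\vt\la^d$, then}
\begin{equation}\label{model}
H=\frac{dV_m(\la)}\la,\qquad R_\Si=-\frac{d(d-1)}{\la^2},\qquad L=-\Delta+\frac d{\la^n}\left(\la^{n-2}+nm\right).
\end{equation}

First let $\Om^0=\Om$. By Step 1 and Lemma \ref{lemY}, $\la_\mu(H)$ is a constant $\la$ with $|\Si|=\vt\la^d$. So $H$ is constant and $\Si$ is smooth. The remaining claims follow from Lemma \ref{lemY} and \eqref{cmc}.

In general $(\Om^0,\mu)\in\cE$ by \eqref{hull0}, so the above applies to $\Si^0$. If $\Om^0\ne\Om$, then $\Si^0$ has a minimal open part, and hence is minimal. Its area radius is at least $r$, and so equals $r$ by \eqref{model}. This contradicts the strict outer-minimizing property of $\p M$.

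Note that the constant potential in \eqref{model} is positive, because $\la>r_c$ and $m>m_c$.

\medskip\noindent{\bf Step 3:} {\it for $(\Om,\mu)\in\cE$ and $\delta>0$ there is $(\Om',\mu')\in\cE$ with $\Om'\supset\Om$ and $\vol(\Om'\setminus\Om)=\delta$.}

For $\alpha>0$ maximize $\fm_{\mu'}(\Si')+\alpha\vol(\Om'\setminus\Om)$ over $\mu'\ge\mu_c$ and $\Om'\in\cK_0$ with $\Om'\supset\Om$ and $\vol(\Om'\setminus\Om)\le\delta$. The maximum is attained, with $\mu'$ bounded, because the areas are bounded and $\Phi_{\mu'}\le C\mu'^{1/n}$. By \eqref{hull0} and Lemma \ref{lemmax}, the $0$-hull of a maximizer exceeds $\Om$ in volume by at least $\delta$.

Let $\alpha\to0$. The maximizers and their hulls subconverge to regions $\Om'\subset\Om''$ of equal perimeter, and $\Om'$ occurs in $\cE$. By Step 2, $\Om'=\Om''$. Hence $\vol(\Om'\setminus\Om)=\delta$.

\medskip\noindent{\bf Step 4:} {\it conclusion.}

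Let $(\Om,\mu)\in\cE$. Since $L$ is invertible, near $\Si$ there is a unique hypersurface $\Si_h$ of constant mean curvature $h$ for each $h$ near $H$. These hypersurfaces foliate a neighborhood of $\Si$. The hypersurfaces of Step 3 have constant mean curvature and converge to $\Si$ in $C^1$ as $\delta\to0$, hence smoothly. So they are exactly the leaves on the outer side of $\Si$.

The speed of the foliation solves $L\varphi=1$, and is therefore constant on each leaf by \eqref{model}. Thus the leaves are parallel and umbilic, and on the outer side of $\Si$
\[
g=\frac{d\la^2}{V_m(\la)^2}+\la^2g_0
\]
for a fixed metric $g_0$. Start from $\p M$. By Lemma \ref{lemreg} and Theorem \ref{thmK}, a bounded increasing limit of regions in $\cE$ is again in $\c E$, so this description continues to all of $M$.

The metric $g_0$ on $\p M$ has scalar curvature $-d(d-1)$ and volume $\vt$, and $\pi|_{\p M}$ has degree one. By (S), $g_0$ has least volume among metrics with this scalar curvature, so it is Einstein \cite{Sch}. By Besson, Courtois and Gallot \cite{BCG}, a closed manifold of dimension $d\ge3$ with $\Ric\ge-(d-1)$, volume $\vt$ and a degree one map to $N$ is isometric to $N$. Hence $(M,g)$ is the Kottler space over $N$. \qed

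\medskip
\noindent{\it Proof of Theorem \ref{thm4}.}
Let $\hat M\to M$ be the covering corresponding to $\pi_1(N)$. The end of $M$ lifts isometrically to an end $E$ of $\hat M$. Since $N$ is aspherical, the projection $E\to N$ extends to $\hat M$.

Fix a large $\varrho$, let $E_\varrho=E\cap\{\rho>\varrho\}$, and let $\ve\in(0,1)$. Minimize
\[
|\p U|+\ve\vol(U\setminus E_\varrho)
\]
among sets $U\supset E_\varrho$ in $\hat M$, counting also the perimeter on $\p\hat M$. A minimizer exists by local compactness and lower semicontinuity. The far slices have $H>\ve$ and $\p\hat M$ has $H=0$, so $\p U$ touches neither $\p E_\varrho$ nor $\p\hat M$. The density estimates are uniform on $\hat M$, so $\p U$ and the closure of $U\setminus E_\varrho$ are compact. By minimality $U$ is connected.

Thus $\overline U$ is an ALH manifold of mass $m$ which retracts onto its end. Its boundary is smooth, outer-minimizing and stable, with constant mean curvature $\ve$. Write $|\p U|=\vt r_\ve^d$. Then $r_\ve$ is bounded independently of $\ve$, and \eqref{eig} gives $r_\ve^2(1-\ve^2/d^2)\ge r_c^2$. In particular the value of $\mu$ with $\la_\mu(\ve)=r_\ve$ is at least $\mu_c$. By Theorem \ref{thm3} and \eqref{cmc},
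\[
2m\ge r_\ve^n\Big(1-\frac{\ve^2}{d^2}\Big)-r_\ve^{n-2}.
\]
The projection of $\p U$ to $M$ is a cycle homologous to the slices. As $\p M$ is outer-minimizing, such a cycle has area at least $|\p M|$. Hence $r_\ve\ge\bar r$. The function $r^n-r^{n-2}$ is increasing for $r\ge r_c$, and letting $\ve\to0$ completes the proof. \qed

\end{document}
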